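# Diffusive Transport in the Planar Lorentz Mirror Model from Loop-Erased Switching

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the transport exponents of the planar Lorentz mirror model at every mirror density $0<p<1$. The mean square of the maximal displacement of a light ray up to time $t$ is $t^{1+o(1)}$, and a slab of thickness $\ell$ transmits a fraction $\ell^{-1+o(1)}$ of the incoming rays. On a cylinder of even circumference $n$, the localization length is $n^{1+o(1)}$, which improves the earlier bound $O(n^{10})$ to the optimal exponent. The upper bounds all come from showing that an annulus of size $r$ is crossed only $r^{o(1)}$ times. To prove this, we reconnect trajectories at vertices that can be recovered afterwards by loop erasure.

*Keywords:* Fick's law; Localization length; Loop erasure; Lorentz lattice gas; Mirror model

## 1 Introduction

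The Lorentz mirror model [1] is a basic test case for deriving diffusion from deterministic, reversible motion. Two-sided diagonal mirrors are placed at random on the vertices of $\mathbb Z^2$, and a light ray travels along the edges. The ray meets the same mirror when it returns to a vertex, so its motion is not Markovian. In the plane such returns matter at all scales.

Simulations and field theory give a precise picture [2, 3]. At every density $0<p<1$, the number of trajectories crossing a large square should grow only logarithmically. Up to logarithms, rays should then be diffusive, slabs should obey Fick's law, and an even cylinder should confine light within a length proportional to its circumference.

Rigorous results have remained far from these predictions. A parity argument shows that long trajectories exist [4], and the localization length on an even cylinder is $O(n^{10})$ [5]. To our knowledge, the predicted exponents have not been established at any density $0<p<1$. The model has no known monotonicity, and changing one mirror can reroute two trajectories over their entire length.

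We establish all three exponents at every such density. The argument has two parts. The first shows that few long pieces of trajectories can avoid one another. The second uses the resulting contacts to turn incoming trajectories back, at a rate that matches Ohm's law up to a small loss.

Sec. 2 defines the model and states the result. Sec. 3 introduces the switching operation and carries out the first part, and Sec. 4 carries out the second. In Sec. 5 we derive the transport bounds. Earlier work is discussed in Sec. 6, and the longer proofs are in the appendices.

## 2 Transport in a Random Mirror Environment

### 2.1 Rays, Segments and Strands

A configuration $\omega$ assigns to each vertex one of the three pairings of its four edges. The vertices are independent. The straight pairing has probability $1-p$, and each of the two mirrors has probability $p/2$. We fix $p\in(0,1)$ and put $\kappa=\min(p/2,1-p)$. Constants, and the meaning of "large", depend only on $p$. Distances are in the sup norm.

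The pairings partition the edges into *trajectories*, which are closed or bi-infinite. A *ray* follows a trajectory from a given directed edge. A *segment* is a finite run of consecutive distinct edges of a trajectory. It *visits* the vertices at which its consecutive edges are paired, and its diameter is that of the set of visited vertices. Two segments are *disjoint* if they visit no common vertex.

Every vertex receives exactly two visits in total. In particular, a vertex visited by two edge-disjoint segments is visited once by each and by nothing else.

A *port* of a rectangle $D$ of vertices is an edge with exactly one endpoint in $D$. A ray entering through a port leaves through another, and the segment it traces is a *strand* of $D$. We use the same terms for finite cylinders. The basic planar fact is:

> **(P)** Two walks in a rectangle that join interlaced pairs of ports have a common vertex.

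Let $Q_r(x)=x+[-r,r]^2$ and $Q_r=Q_r(0)$. Our central quantity is
$$K_r(x)=\#\{\text{ports of }Q_{2r}(x)\text{ whose strand visits }Q_r(x)\},\qquad K_r=K_r(0).$$
It bounds other counts as follows.

> **(C)** Consider pieces of rays with no directed edge in common. At most $K_r(x)$ of them start in $Q_r(x)$ and reach distance greater than $3r$ from their start.

Indeed, their first exits from $Q_{2r}(x)$ are distinct ports counted by $K_r(x)$.

### 2.2 The Transport Exponents

We consider three observables.

- **Displacement.** If $X_0,X_1,\dots$ are the vertices visited by the ray from a fixed directed edge, let $\Delta_t=\max_{s\le t}|X_s-X_0|$.
- **Transmission.** Let $\theta(\ell)$ be the probability that a ray entering $[1,\ell]\times\mathbb Z$ from the left first leaves on the right.
- **Cylinder crossings.** For the model on $\mathbb Z\times\mathbb Z/n\mathbb Z$, let $Z_\ell$ be the number of strands joining the two ends of $[1,\ell]\times\mathbb Z/n\mathbb Z$. It is nonincreasing in $\ell$ and has the parity of $n$.

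**Theorem 1.** *For each $p\in(0,1)$ there are $c,C>0$ such that the following hold with $g(r)=\exp\big(C(\log r)^{7/8}\big)$.*

*(a) For large $t$,* $\quad ct\le \mathbb E\,\Delta_t^2\le t\,g(t)$.

*(b) For large $\ell$,* $\quad c/\ell\le\theta(\ell)\le g(\ell)/\ell$.

*(c) For large even $n$ and all $\ell\ge1$,*
$$1-(19/20)^{\lfloor n/(5\ell)\rfloor}\;\le\;\mathbb P(Z_\ell>0)\;\le\;2^{\,1-\ell/(n g(n))}.$$

Since $g(r)=r^{o(1)}$, the exponents in the upper and lower bounds agree. By (c), with high probability all trajectories meeting a given column of the cylinder stay within distance $n^{1+o(1)}$ of it.

## 3 Loop-Erased Switching

We compare probabilities by changing pairings, always within a finite window. Suppose that each $\omega$ in an event $E$ is given a list of at least $a(\omega)$ configurations, each differing from $\omega$ at no more than $k$ vertices. Suppose also that each $\omega'$ occurs at most $b(\omega')$ times in all the lists together. Changing one pairing multiplies the probability by at least $\kappa$, so
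$$\kappa^k\,\mathbb E[a;E]\le\mathbb E[b].\tag{1}$$

### 3.1 Recovering the Switched Vertex

**A first attempt.** One could reconnect two segments at an arbitrary common vertex. To undo the change one would have to name that vertex. This puts a power of the system size into $b$, which is too costly for sharp exponents.

**Using the loop erasure.** Following an idea of Fomin [6], we choose a vertex that the new segments determine. Let $\mathrm{LE}(A)$ be the chronological loop erasure of the sequence of vertices visited by a directed segment $A$. Let $B$ be a segment or closed trajectory that is edge-disjoint from $A$. We say that $B$ *hits* $A$ if it visits a vertex of $\mathrm{LE}(A)$.

**Lemma 1.** *Suppose that $B$ hits $A$. Let $v$ be the first vertex of $\mathrm{LE}(A)$ visited by $B$, and let $A^+$ be the part of $A$ after $v$. Let $A'$ be any walk that follows $A$ up to $v$ and then stays on $B$. Let $B'$ be any set of vertices of $A^+\cup B$ that contains $v$. Then $v$ is the first vertex of $\mathrm{LE}(A')$ in $B'$.*

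*Proof.* Let $\lambda$ be the part of $\mathrm{LE}(A)$ before $v$. The segment $A$ visits $v$ only once, and $v$ is never erased. Hence the loop erasure of $A$ up to $v$ is $\lambda v$, and $A^+$ avoids $\lambda$. By the choice of $v$, $B$ also avoids $\lambda$. Thus $\mathrm{LE}(A')$ begins with $\lambda v$, and $B'$ avoids $\lambda$. ∎

### 3.2 Disjoint Segments Are Few

To use Lemma 1 we need many hits, so we first rule out large disjoint families. The key case is that of two families crossing each other.

**Proposition 1.** *Let $D$ be a rectangle with $|\partial D|$ ports, and let $I_1,I_2,I_3,I_4$ be disjoint intervals of ports in cyclic order. The probability that there are both $2t$ pairwise disjoint strands from $I_1$ to $I_3$ and $2t$ pairwise disjoint strands from $I_2$ to $I_4$ is at most*
$$|\partial D|^{8t}(1+\kappa)^{-t^2}.$$

The proof is in Appendix A.1. Half of the strands are left untouched and serve as a coordinate system. The others can be switched at any subset of $t^2$ contacts, and the original configuration can still be read off.

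By lattice symmetry, one likely disjoint family produces a second family that crosses it. In Appendix A.2 we combine this with Reimer's inequality to obtain the following.

**Proposition 2.** *Let $N$ be large, $L=\log N$ and $1\le r\le N$. With probability at least $1-e^{-L^3}$, the box $Q_{3r}$ contains at most $h=e^{17\sqrt L}$ pairwise disjoint segments of diameter at least $r$.*

## 4 The Number of Crossings of an Annulus

**Theorem 2.** *There is $C$ such that, for large $r$,*
$$\mathbb P\Big(K_r>\exp\big(C(\log r)^{7/8}\big)\Big)\le e^{-(\log r)^2}.$$

We prove this in Appendix B. Here we outline the mechanism, leaving out subpolynomial losses.

Suppose that annuli of size $m$ have at most $G$ crossings, and let $r=Mm$. Follow the strands of $Q_{2r}$ inwards through about $M$ layers of thickness of order $m$. If $Y$ of them pass through a layer, about $Y^2/M$ pairs arrive within distance $m$ of each other. Proposition 2 forces many of these pairs to hit.

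Switching such a pair turns both strands back. By Lemma 1, the switch can be undone once we name the strand that was turned back and one of about $G$ local strands. By (1), the layer therefore turns back about $Y^2/(MG)$ strands. After $M$ layers, about $G$ remain. Thus the bound at scale $Mm$ is nearly the bound at scale $m$.

## 5 From Crossings to Transport

Theorem 2 and the trivial bound $K_r\le20r$ give $\mathbb EK_r\le g(r)$ for large $r$. From here on we enlarge the constant in $g$ when needed.

### 5.1 Upper Bounds in the Plane

**Displacement.** A ray with $X_0\in Q_r$ and $\Delta_t>3r$ leaves $Q_{2r}$ within $t$ steps, through a port counted by $K_r$. The port and the exit time determine the initial edge. By lattice symmetry,
$$4(2r+1)^2\,\mathbb P(\Delta_t>3r)\le t\,\mathbb EK_r .$$
Since $\Delta_t\le t$, summation gives $\mathbb E\Delta_t^2\le 9+Ct\sum_{r\le t}\mathbb EK_r/r$. This is the upper bound in Theorem 1(a).

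**Transmission.** Let $\rho(r)$ be the probability that a ray entering the half-plane $[1,\infty)\times\mathbb Z$ reaches distance greater than $r$ from its first vertex before it leaves. Until they leave, rays from different entries share no directed edge. Hence (C) gives $(2r+1)\rho(3r)\le\mathbb EK_r$, and so
$$\rho(r)\le g(r)/r\quad\text{for large } r.\tag{2}$$
As $\theta(\ell)\le\rho(\ell-2)$, the upper bound in Theorem 1(b) follows.

### 5.2 Lower Bounds from Parity

The next lemma is a form of the argument of Kozma and Sidoravicius [4].

**Lemma 2.** *For every $r\ge1$, $\mathbb P(K_r\ge1)\ge1/5$.*

*Proof.* On the cylinder of odd circumference $10r+1$, we have $Z_\ell\ge1$ for all $\ell$. Five boxes $Q_r(x)$ cover the first column, so one of them has $K_r(x)\ge1$. Each $K_r(x)$ has the same law as in the plane. ∎

A strand counted by $K_\ell$ enters through one of four sides and crosses the adjacent $\ell$ rows or columns. So a rectangle with $\ell$ columns and $4\ell+1$ rows has a left-to-right strand with probability at least $1/20$. This gives $\theta(\ell)\ge1/(100\ell)$. Placing $\lfloor n/(5\ell)\rfloor$ disjoint copies of the rectangle around the cylinder gives the lower bound in Theorem 1(c). The lower bound in (a) is proved in Appendix C.

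### 5.3 Localization on the Cylinder

Theorem 2 leaves only $n^{o(1)}$ crossings after a length of order $n$. These last crossings need not hit each other, so we connect them through a trajectory that winds around the cylinder. In Appendix D.1 we use (2) and a second parity argument to find such a trajectory with probability $n^{-o(1)}$. In Appendix D.2 we show that at most two switches then remove two crossings, at cost $n^{o(1)}$. This gives the upper bound in Theorem 1(c).

## 6 Related Work

The model is due to Ruijgrok and Cohen [1]. At $p=1$ its trajectories are boundaries of critical percolation clusters, and all are closed [7]. For $p<1$ trajectories cross, and that correspondence is lost. Kozma and Sidoravicius [4] proved that a ray reaches distance $n$ with probability at least $1/(2n+1)$. Their parity argument underlies all of our lower bounds.

The closest earlier result is Li's bound $O(n^{10})$ on the localization length [5], and our use of local changes to block the cylinder is in the spirit of that work. Ryan [8] obtained a length of order $p^{-2}$ when $p=O(1/n)$. Theorem 1(c) concerns fixed $p$ and identifies the exponent.

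Diffusive behavior has been established in higher dimensions. Elboim, Gloria and Hernández [9] treat dimensions at least four and small $p$, for times up to any power of $1/p$. Lefevere [10] proved Fick's law for a related lattice Lorentz gas in high dimension. Our bounds need no small parameter and hold at all large scales, but they rely on planarity.

Several of our tools come from other problems. Exchanging tails at the first intersection with a loop erasure is Fomin's device [6]. Inequality (1) is the multi-valued map principle, used for instance for self-avoiding walks [11]. Appendix A.2 uses Reimer's inequality [12], and the recursion in Appendix C follows Gouéré's scheme for continuum percolation [13]. The parity count in Appendix D.1 is a version of an argument for invariant matchings on the line [14].

## 7 Conclusion

We have shown that the planar mirror model has the diffusive exponents for maximal displacement, transmission and cylinder localization at every density $0<p<1$. Each upper bound rests on choosing the vertex of a switch so that the switch is cheap to undo.

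Two questions remain open. The predicted growth of the number of crossings is logarithmic, whereas our bound is $\exp(C(\log r)^{7/8})$. We also do not prove the conjecture that every trajectory in the plane is closed.

## Appendix A Disjoint Segments

### A.1 Proof of Proposition 1

Fix the $8t$ ports of the strands. It suffices to show that the corresponding event $E$ has probability at most $(1+\kappa)^{-t^2}$.

Call the strands $A_1,\dots,A_{2t}$ and $B_1,\dots,B_{2t}$, numbered by the cyclic order of their ports in $I_1$ and $I_2$. Direct each $A_i$ from $I_1$ to $I_3$. Extending a walk along strands to their ports and applying (P) gives two facts.

1. A walk from a vertex of $A_i$ to a vertex of $A_{i'}$ meets every $A_k$ with $k$ between $i$ and $i'$. The same holds for the $B$ family.
2. A walk from $I_1$ to $I_3$ meets every $B_k$. A walk from a vertex of $B_j$ to $I_3$ meets every $B_k$ with $k>j$.

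We call strands of even index *active* and strands of odd index *fences*.

**Encoding.** Let $S$ be any subset of the $t^2$ pairs $(i,j)$ of even indices. For each even $i$, list the $j$ with $(i,j)\in S$ as $j_1<j_2<\cdots$. Put $A_i^0=A_i$. Recursively, let $v_{i,k}$ be the first vertex of $\mathrm{LE}(A_i^{k-1})$ visited by $B_{j_k}$, and let $A_i^k$ be the part of $A_i$ after $v_{i,k}$. This vertex exists by fact 2.

Change the pairings at these $|S|$ distinct vertices, one at a time in a fixed order. If the two visits currently belong to different strands, take either new pairing, by a fixed rule. If they belong to the same strand, take the pairing that reverses the portion between the two visits. No closed loop is created.

Call the result $\omega^S$. Its fences are unchanged, and the strands from its active ports cover exactly the originally active edges.

**Locating the switches approximately.** In $\omega^S$, cut the strands from the active ports at every fence vertex. Call the resulting segments *excursions*. Label an end of an excursion $A$ if it is at a vertex of a $B$ fence or at a port in $I_1\cup I_3$, and label it $B$ otherwise. Strands of one family are disjoint, so the label records the original family of the end edge. An excursion is *mixed* if its two labels differ. All of this is determined by $\omega^S$.

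By fact 1, a connected set of non-fence vertices contains at most one switched vertex. From a switched vertex $v$, each of the four arms therefore follows its original strand to a fence or a port without meeting a switched vertex. The four arms form exactly two mixed excursions.

Every mixed excursion arises in this way, since the family changes only at switched vertices. Moreover, two mixed excursions visit a common vertex if and only if they come from the same switched vertex. Each mixed excursion thus has a recognizable partner.

**Decoding.** Suppose that we have recovered the first edge of $A_i^{k-1}$; for $k=1$ it is a known port. Follow the ray of $\omega^S$ from this edge. When $k>1$, disregard the mixed excursion in which the ray starts.

If the ray meets no further mixed excursion, it is the rest of $A_i$. Otherwise, let $A'$ be the ray up to the end of the next mixed excursion, and let $B'$ be the partner of that excursion. Then $A'$ follows $A_i^{k-1}$ to $v_{i,k}$ and continues on $B_{j_k}$, while $B'$ consists of the other two arms. Lemma 1 recovers $v_{i,k}$. The edge of $B'$ leaving $v_{i,k}$ towards the end labeled $A$ is the first edge of $A_i^k$.

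By induction we recover all switched vertices and their original pairings. Hence $(\omega,S)\mapsto\omega^S$ is injective, and
$$1\ge\mathbb P(E)\sum_S\kappa^{|S|}=\mathbb P(E)(1+\kappa)^{t^2}.\qquad∎$$

### A.2 Proof of Proposition 2

Put $k=\lceil e^{4\sqrt L}\rceil$. If $r\le k$, then $Q_{3r}$ has fewer than $h$ vertices. Otherwise let $u=\lfloor r/(k+1)\rfloor$, and group the columns and the rows into consecutive *bands* of $u$ each. The box $Q_{3r}$ meets at most $15k$ bands in each direction.

A *horizontal traversal of width $w$* is a segment that enters a strip of $w$ consecutive column bands on one side, stays in it, and leaves on the other side. We call it

- *flat* if it meets at most $w$ row bands;
- *slanted* if its first and last edges lie in different row bands.

Vertical traversals are treated symmetrically. A traversal is *good* if it is flat or slanted.

**Step 1: every segment in $Q_{3r}$ of diameter at least $r$ contains a good traversal.** Such a segment contains a traversal of width $k$. Suppose that it contains no good traversal, and consider any traversal $\alpha_w$ in it of width $w\ge60$.

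A traversal of width $j\ge2$ that is not flat contains a perpendicular traversal of width $j-1$. We obtain nested traversals $\alpha_w\supset\alpha_{w-1}\supset\cdots$ with alternating directions.

Measure displacements between the midpoints of end edges. In the direction of $\alpha_j$, the displacement of $\alpha_j$ has size $ju$. That of $\alpha_{j-1}$ has size less than $u$, because it is not slanted. One of the two parts of $\alpha_j$ outside $\alpha_{j-1}$ therefore has displacement greater than $(j-1)u/2$. For $j\ge w/2$, this part contains a traversal of width at least $(j-1)/2-2\ge w/5$.

Thus $\alpha_w$ contains at least $w/2$ traversals of width at least $w/5$, no two of which share a visit. Iterating from $w=k$, the segment makes at least
$$(\sqrt k/2)^{\lfloor\log_5\sqrt k\rfloor}=\exp\big((4/\log5+o(1))L\big)$$
visits. Since $4/\log 5>2$, this exceeds the $2(6r+1)^2\le98N^2$ visits available, a contradiction.

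**Step 2: each class of good traversals is small.** Every good traversal is a strand between two port intervals $I_1,I_3$ of a rectangle, in one of the following ways.

- A flat traversal joins opposite sides of a square of $w\times w$ bands. A quarter turn of the square maps these sides to the other two, which we call $I_2,I_4$.
- A slanted traversal is a strand of its strip, truncated to the bands that meet $Q_{3r}$. It joins the ports of one band on one side to the ports of a different band on the other side. Reflection exchanging the two sides maps these intervals to intervals $I_2,I_4$ interlaced with them.

There are at most $4(15k)^4$ such classes. For a given class, let $X$ be the largest number of pairwise disjoint strands from $I_1$ to $I_3$. Both symmetries preserve the law. With $t=\lceil L^2\rceil$, Proposition 1 gives
$$2\,\mathbb P(X\ge2t)-1\le(CN)^{8t}(1+\kappa)^{-t^2}\le\tfrac12 .$$

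Reimer's inequality [12] states that, in a finite product probability space, the probability that two events are certified by disjoint sets of coordinates is at most the product of their probabilities. A strand is certified by the vertices it visits. Hence $\mathbb P(X\ge2tj)\le(3/4)^j$ for every $j\ge1$.

Take $j=\lceil L^4\rceil$ and sum over the classes. Outside an event of probability $e^{-L^3}$, Step 1 bounds the number of disjoint segments by $8(15k)^4tj\le h$. ∎

## Appendix B Proof of Theorem 2

Let $N$ be large, with $L$ and $h$ as in Proposition 2. Put
$$\Lambda=\lceil e^{L^{3/4}}\rceil,\qquad b=\lceil L^{1/8}\rceil,\qquad M=\Lambda^b,\qquad h'=2h+1 .$$

### B.1 Passing from Scale $m$ to Scale $Mm$

Let $m=\Lambda^J$ with $J\ge1$, and suppose that $r=Mm\le N$. Then $J\le L^{1/4}$. Put $s_j=m\Lambda^{-j}$ for $0\le j\le J$.

Given $G\ge M$, let $\mathcal G$ be the event that, for all $x\in Q_{2r}$ and all $j$,

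- $K_{s_j}(x)\le G$, and
- $Q_{3s_j}(x)$ contains at most $h$ pairwise disjoint segments of diameter at least $s_j$.

We show that, for some $W=\exp(O(L^{3/4}))$ depending only on $N$ and $p$,
$$\mathbb P(K_r\ge T)\le20N\big(\mathbb P(\mathcal G^c)+e^{-L^4/80}\big),\qquad T=L^4WG.\tag{3}$$
Put $V=(450h')^{J+1}$, which is $\exp(O(L^{3/4}))$. We take $W\ge440\,\kappa^{-1}J\Lambda^2V$.

For $1\le i\le I=\lfloor M/20\rfloor$, let $D_i=Q_{2r-20mi}$. Let $Y_i$ be the number of ports of $Q_{2r}$ whose strand visits $D_i$. Then
$$20N\ge Y_1\ge\dots\ge Y_I\ge K_r .$$
Fix $i<I$, and call the ports counted by $Y_{i+1}$ *survivors*. The rays from different survivors are edge-disjoint until they first enter $D_{i+1}$. This holds even for the two ends of one strand.

**Legs.** Tile the plane by $s_j\times s_j$ *cells* for each $j$. For such a cell $c$, let $c^+$ be the concentric square of side $5s_j$.

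Along the ray from a survivor $e$, let $\tau_0$ be the time of the first visit to $D_i$. Let $c_j(e)$ be the cell of side $s_j$ occupied at time $\tau_j$, and let $\tau_{j+1}$ be the first later time outside $c_j(e)^+$. For $j<J$, the *$j$-th leg* of $e$ is the segment making the visits at times $\tau_j,\dots,\tau_{j+1}-1$.

All these squares and legs lie within distance $4m$ of the vertex visited at time $\tau_0$. In particular they lie in $Q_{2r}\setminus D_{i+1}$.

**Legs from one cell must hit.** On $\mathcal G$, suppose that $y$ legs start in the same cell $c$ of side $s_j$, and that none hits another. We claim that $y\le h'$.

Number the legs by the cyclic order of their exit ports from $c^+$. Call the part of a leg after its last visit to $c$ its *final part*. It has diameter at least $s_j$.

Suppose that the final parts of two cyclically non-adjacent legs meet. Together they give a walk between their two ports. Choose two other legs whose ports interlace these. Their loop erasures, joined through $c$, give a second walk. The first walk avoids $c$ and both loop erasures, contradicting (P). The legs with even numbers therefore have pairwise disjoint final parts. Hence $\lfloor y/2\rfloor\le h$, proving the claim.

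**Counting possible switches.** Call two cells of the same size *near* if their indices differ by at most $7$ in each coordinate. For survivors $e,f$ and $j<J$, call $(e,f,j)$ *admissible* if

1. $c_j(e)=c_j(f)$;
2. the $j$-th leg of $f$ hits that of $e$;
3. $c_{j+1}(e)$ and $c_{j+1}(f)$ are not near.

Assume $\mathcal G$ and $Y:=Y_{i+1}\ge T$. Let $F_j$ count the ordered pairs of survivors with $c_j(e)=c_j(f)$, including $e=f$. The boundary of $D_i$ meets at most $20M$ cells of side $m$, and a vertex has only two visits. Therefore
$$F_0\ge Y^2/(20M),\qquad F_J\le2Y .$$
Since $Y>40MV$, some $j<J$ satisfies $F_{j+1}\le F_j/(450h')$. The first such $j$ also satisfies $F_j\ge F_0(450h')^{-J}$.

Within each cell of side $s_j$, join two survivors if the $j$-th leg of one hits that of the other. These graphs have independence number at most $h'$. By Turán's theorem, at least $F_j/h'$ ordered pairs are joined or equal.

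By Cauchy–Schwarz, at most $225F_{j+1}\le F_j/(2h')$ ordered pairs have near cells at level $j+1$. These include all equal pairs. At least half of the remaining joined pairs satisfy condition 2. The number of admissible triples is thus at least
$$\frac{F_j}{4h'}\ge\frac{Y^2}{20MV}.\tag{4}$$

**The switch.** For an admissible triple, let $A$ and $B$ be the $j$-th legs of $e$ and $f$. At the vertex $v$ of Lemma 1, pair their two incoming edges together and their two outgoing edges together.

In the new configuration $\omega'$, a strand joins $e$ to $f$. It visits $D_i$ but not $D_{i+1}$. The rays from all other ports are unchanged until they enter $D_{i+1}$ or leave $Q_{2r}$. Hence $Y_i(\omega')=Y_i(\omega)\ge T$.

The outgoing parts of $A$ and $B$ form a strand $B'$ of $c_j(e)^+$. By condition 3, its first and last vertices are more than $3s_{j+1}$ apart.

**Undoing the switch.** Given $\omega'$, there are at most $(Y_i-Y_{i+1})(\omega')$ choices of $e$ and $J$ choices of $j$. These determine $f$. They also determine $c_j(e)$ and the times $\tau_j$ for both ports, since the two rays are unchanged up to $v$. We therefore know the segment $A'$ formed by the incoming parts of $A$ and $B$.

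The square $c_j(e)^+$ is covered by $9\Lambda^2$ boxes of radius $s_{j+1}$. By (C), in $\omega$ it has at most $9\Lambda^2G$ strands whose first and last vertices are more than $3s_{j+1}$ apart. A switch creates at most two new strands, so there are at most $11\Lambda^2G$ choices of $B'$. Lemma 1 then gives $v$, and there are two choices for the old pairing.

Combining this count with (1) and (4),
$$\mathbb E\big[Y_{i+1}^2;\ \mathcal G,\ Y_{i+1}\ge T\big]\le MWG\;\mathbb E\big[Y_i-Y_{i+1};\ Y_i\ge T\big].$$
Put $x_i=\mathbb E[Y_i;Y_i\ge T]$ and $\varepsilon=20N\,\mathbb P(\mathcal G^c)$. The left side is at least $T(x_{i+1}-\varepsilon)$. The expectation on the right is at most $x_i-x_{i+1}$. Hence
$$x_{i+1}-\varepsilon\le\frac{x_i-\varepsilon}{1+L^4/M}.$$
Iterating $I-1\ge M/40$ times gives $x_I\le\varepsilon+20Ne^{-L^4/80}$, which proves (3).

### B.2 Induction over Scales

Put $G_k=20M(L^4W)^k$. We claim that every $r=\Lambda^a\le N$ with $a\le(k+1)b$ satisfies
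$$\mathbb P(K_r>G_k)\le N^{5k}e^{-L^3}.$$
For $k=0$ this follows from $K_r\le20r$. For $k\ge1$, only the range $kb<a\le(k+1)b$ is new. There we apply (3) with $G=G_{k-1}$. The induction hypothesis, Proposition 2 and a union bound give $\mathbb P(\mathcal G^c)\le N^{5k-2}e^{-L^3}$, and the claim follows.

Only $k\le L^{1/8}$ is needed, and for these $k$ we have $G_k=\exp(O(L^{7/8}))$. Finally, choose a power $s$ of $\Lambda$ with $N/(5\Lambda)<s\le N/5$. By (C), $K_N$ is at most a sum of $O(\Lambda^2)$ variables $K_s(x)$. This proves Theorem 2 for $r=N$. ∎

## Appendix C Proof of the Lower Bound in Theorem 1(a)

Fix $t>50$ and put $\delta=\mathbb E\Delta_{2t}^2/t$. An *escape at $(x,r)$* is a segment that starts with a visit to $Q_r(x)$ and ends on first leaving $Q_{2r}(x)$. It is *slow* if it makes at least $t$ visits. It is *fast* if it makes fewer than $t$ visits and its trajectory has at least $t$ edges.

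Let $\Phi$ count the directed edges whose ray visits both $Q_r(x)$ and the complement of $Q_{2r}(x)$ within $2t$ steps. Such a ray has $\Delta_{2t}\ge r/2$, and hence $|x-X_0|\le3\Delta_{2t}$. By translation invariance,
$$\mathbb E\Phi\le4\,\mathbb E(6\Delta_{2t}+1)^2\le196\,\delta t .$$
If a fast escape exists, then its first edge and the $t-1$ preceding edges are counted by $\Phi$. A fast escape at $(x,r)$ therefore has probability at most $196\delta$.

Let $\pi(r)$ be the probability of a slow escape at $(0,r)$. This event depends only on $Q_{2r}$, and $\pi(1)=0$. Cover the boundaries of $Q_{11r}$ and $Q_{17r}$ by a bounded number of boxes $Q_r(x)$ centered on them. A slow escape at $(0,10r)$ contains an escape from one box of each cover, and each of these is slow or fast. The two doubled boxes are disjoint. Thus, for an absolute constant $C_0$,
$$\pi(10r)\le C_0\,\pi(r)^2+C_0\,\delta .$$

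If $\delta\le1/(4C_0^2)$, induction gives $\pi(10^j)\le2C_0\delta$ for all $j$. For $r\ge t$ every escape is slow, so $\pi(r)\ge1/5$ by Lemma 2. Hence $\delta$ is bounded below by a positive constant. Monotonicity of $\Delta_t$ covers odd times. ∎

## Appendix D Proof of the Upper Bound in Theorem 1(c)

Fix the constant in $g$ so that Theorem 2 and (2) hold with it. For large $n$, put
$$R_1=\lceil n\,g(n)^2\rceil,\qquad R_2=\lceil n\,g(n)^4\rceil,\qquad R=R_2+2,\qquad d=2R_1+2n+1 .$$
Since $g(R_2)\le g(n)^{3/2}$, (2) shows that $n\rho(R_1)$ and $d\rho(R_2)$ tend to zero.

### D.1 Winding Trajectories

**Lemma 3.** *A ray entering a half-cylinder of circumference $n$ has probability at least $1/(4d)$ of tracing a closed walk with nonzero winding number before it leaves the first $R$ columns.*

*Proof.* We start in the half-plane, whose ports are indexed by $y\in\mathbb Z$. A strand joining $y$ to $y'$ is an *arc* of *span* $|y-y'|$. Let $U(y)$ count the arcs of span at most $n$ from a port $\le y$ to a port $>y$. If $y$ is an end of an arc of span at most $n$, then $U(y)-U(y-1)=\pm1$. Since $d$ is odd, $U(0)\equiv U(d)\pmod 2$ implies that some port in $[1,d]$ is not such an end.

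Define $\widetilde U(y)$ by counting only the arcs that stay within distance $R_1$ of the vertex at their lower port. It differs from $U(y)$ with probability at most $n\rho(R_1)$. The variables $\widetilde U(0)$ and $\widetilde U(d)$ are independent and identically distributed, so their parities agree with probability at least $1/2$. Hence, with probability at least
$$\tfrac12-2n\rho(R_1)-d\rho(R_2)\ge\tfrac14,$$
some port in $[1,d]$ starts an arc of span greater than $n$ that stays within distance $R_2$ of its first vertex. A given port does so with probability at least $1/(4d)$.

By (P), such an arc meets its translate by $(0,n)$. Stop the ray when it first arrives at a vertex that differs from an earlier one by a nonzero multiple of $(0,n)$. The vertices visited before this arrival project injectively to the cylinder. The projected edge sequence therefore has the same probability in the cylinder model, and it contains a winding closed walk. Distinct stopped sequences give disjoint events, so we may sum over them. ∎

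### D.2 Removing the Last Crossings

Fix $\ell\ge0$ and let $D=[1,\ell+3R]\times\mathbb Z/n\mathbb Z$. Call columns $\ell+R+1,\dots,\ell+2R$ the *middle*.

**Marked edges.** Let $s=\lfloor n/10\rfloor$. Cover columns $\ell+R+1,\dots,\ell+3R$ by $O(R/n)$ boxes $Q_s(x)$. Call an edge *marked* if it is a port counted by one of these $K_s(x)$. Any segment that visits one of these columns, and also a vertex at distance greater than $3s$ from that visit, contains a marked edge.

Let $\mathcal G$ be the event that all these $K_s(x)$ are at most $g(n)$. By Theorem 2, $\mathbb P(\mathcal G^c)\le n^{-10}$. One switch changes each $K_s(x)$ by at most $4$. So there is $H=O(g(n)^5)$ such that any configuration within two switches of $\mathcal G$ has at most $H$ marked edges. In particular $Z_{\ell+3R}\le H$ on $\mathcal G$, and taking $\ell=0$ gives
$$\mathbb EZ_{3R}\le2H.\tag{5}$$

Let $X$ count the rays entering the middle from the left that wind as in Lemma 3. Then $n\ge X$ and $\mathbb EX\ge n/(4d)$. These rays share no directed edge, and each contains a marked edge, so $X\le2H$ on $\mathcal G$. The event $\mathcal W=\mathcal G\cap\{X\ge1\}$ therefore has probability at least
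$$q=\frac{n}{16\,dH}.$$
It depends only on columns to the right of $\ell$, so it is independent of $Z_\ell$.

**The configurations to be switched.** Let $\ell\ge1$ and
$$E=\mathcal W\cap\{Z_{\ell+3R}=Z_\ell\ge2\}.$$
The *future* of a strand crossing $D$ is its part from its first entrance into column $\ell+1$ to its right end.

On $E$, let $\gamma$ be a winding closed walk in the middle, and let $\Gamma$ be the strand or closed trajectory of $D$ carrying it. Every strand from the left that reaches column $\ell+1$ crosses $D$. Hence $\Gamma$ is a crossing strand, a strand with both ends on the right, or a closed trajectory.

Choose two distinct futures $A$ and $B$, taking $A$ to be the future of $\Gamma$ if $\Gamma$ crosses. The walk $\gamma$ separates the two ends of the cylinder. Both $\mathrm{LE}(A)$ and $\mathrm{LE}(B)$ therefore meet $\gamma$ before they pass column $\ell+2R$. Let $w$ be the first vertex of $\mathrm{LE}(B)$ on $\gamma$.

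**First switch.** If $\Gamma$ crosses, make no change and put $A_1=A$. Otherwise let $v$ be the first vertex of $\mathrm{LE}(A)$ visited by $\Gamma$. Its column is at most $\ell+2R$. Also $v\ne w$, because the two visits at $v$ belong to $A$ and $\Gamma$. Switch at $v$ so that $A$ continues along $\Gamma$ towards $w$. The new future $A_1$ visits $w$ and ends on the right, and $B$ is unchanged.

This switch can be undone from the left port of $A$, one marked edge and the old pairing:

- If $\Gamma$ was a strand, the other new strand has both ends on the right and visits $v$. It contains a marked edge, which identifies it. Lemma 1, applied to $A_1$ and this strand, recovers $v$.
- If $\Gamma$ was closed, $A_1$ goes around $\Gamma$ and then resumes $A$. The portion along $\Gamma$ contains a marked edge, since $\gamma$ meets every row. Cut $A_1$ at that edge. Lemma 1, applied to the two parts, recovers $v$.

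The two cases are distinguished by whether the marked edge lies on $A_1$.

**Second switch.** Now $A_1$ hits $B$. Let $v'$ be the first vertex of $\mathrm{LE}(B)$ visited by $A_1$. It comes no later than $w$, so its column is at most $\ell+2R$. Pair the two incoming edges at $v'$. This lowers $Z_{\ell+3R}$ by two.

The left port of $B$ identifies the new strand with both ends on the left. It also identifies the part of that strand between the first and last visits to column $\ell+1$, which is formed by the incoming parts of $B$ and $A_1$. One marked edge identifies the new strand with both ends on the right. Lemma 1 recovers $v'$.

**Conclusion.** Neither switch affects a ray from a left port before it enters column $\ell+1$ or returns. So the set of ports counted by $Z_\ell$ is unchanged, and it has at most $H$ elements. Each final configuration thus has at most $(2H^2+1)\cdot2H^2\le6H^4$ preimages, and it satisfies $Z_{\ell+3R}<Z_\ell$. By (1),
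$$q\,\mathbb P(Z_\ell\ge2)\le\mathbb P(E)+\mathbb P(Z_{\ell+3R}<Z_\ell)\le7\kappa^{-2}H^4\;\mathbb E[Z_\ell-Z_{\ell+3R}].$$
Sum over $\ell=3R,6R,\dots,3kR$. Monotonicity and (5) give
$$\mathbb P(Z_{3kR}\ge2)\le\frac{14H^5}{\kappa^2qk}.$$

For even $n$, $Z_\ell$ is even. Taking $k=\lceil28H^5/(\kappa^2q)\rceil$, we obtain a length $\ell_0=3kR\le n\,g(n)^{O(1)}$ with $\mathbb P(Z_{\ell_0}>0)\le1/2$. A crossing of length $\ell$ crosses $\lfloor\ell/\ell_0\rfloor$ independent blocks of length $\ell_0$. Hence $\mathbb P(Z_\ell>0)\le2^{-\lfloor\ell/\ell_0\rfloor}$, and enlarging the constant in $g$ completes the proof. ∎
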